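\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Event}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\gf}{{\bf g}}
\newcommand{\uu}{{\bf u}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The order and the tail of the growth factor\\ in Gaussian Elimination with Partial Pivoting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The loss of precision in Gaussian Elimination with Partial Pivoting (GEPP) is governed by the {\it growth factor}. For the $n\times n$ standard Gaussian matrix, Huang and Tikhomirov proved that the growth factor is typically at most polynomial in $n$, and Urschel recently lowered the bound to $\sqrt n\,e^{O(\sqrt{\log n})}$. We show that its exact order is $\sqrt{n/\log n}$, and that it exceeds this value by a factor $t$ with probability $\exp(-\Theta(\log^2t))$. The constants do not depend on $n$, and the estimate holds for $2\le t\le\theta^n$ with any fixed $\theta<2$. The lower bound removes a factor $\log n$ from the exponent in an estimate of Spielman and Yu. We also show that floating point GEPP with unit roundoff $\uu$ selects the same pivots as exact arithmetic except with probability $\uu\,n^{O(1)}$, which answers a question of Huang and Tikhomirov.
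\end{abstract}

\tableofcontents

\section{Introduction}

Gaussian Elimination with Partial Pivoting (GEPP) computes a factorization $PA=LU$ of an invertible $n\times n$ matrix $A$, where $P$ is a permutation matrix, $L$ is unit lower triangular and $U$ is upper triangular. We describe it without moving the rows. Put $S_1:=A$ and $J_1:=[n]$. Before step $k$, the active matrix $S_k$ has rows indexed by a set $J_k$ of cardinality
$$m_k:=n-k+1$$
and columns indexed by $[k,n]$. The algorithm picks $i_k\in J_k$ maximizing $|(S_k)_{i,k}|$, makes row $i_k$ of $S_k$ the $k$-th row of $U$, and sets $J_{k+1}:=J_k\setminus\{i_k\}$,
$$
(S_{k+1})_{i,j}:=(S_k)_{i,j}-\frac{(S_k)_{i,k}}{(S_k)_{i_k,k}}\,(S_k)_{i_k,j},\qquad i\in J_{k+1},\ j>k.
$$
The {\it growth factor} is
$$
\gf(A):=\frac{M(A)}{\max_{i,j}|A_{i,j}|},\qquad\mbox{where}\quad M(A):=\max_{k,i,j}|(S_k)_{i,j}|.
$$
We write $\hat\gf(A)$ for the same ratio with the $S_k$ replaced by the matrices computed in floating point arithmetic with unit roundoff $\uu$. By Wilkinson's analysis \cite{Wilkinson} (see also \cite[Chapter~9]{Higham}), the relative backward error of GEPP is at most $\uu\,n^{O(1)}\,\hat\gf(A)$. The multipliers are bounded by one in absolute value, so a step at most doubles the largest entry of any column. Hence $\gf(A)\le2^{n-1}$, and there are matrices for which equality holds.

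\medskip

Large growth is almost never seen in practice. To explain this, Trefethen and Schreiber \cite{TS} studied the case where $A$ has independent standard Gaussian entries. Experiments of Edelman (see \cite{EM}) pointed to growth of about $n^{1/2}$, and Trefethen conjectured that $\gf(A)$ exceeds $n^{1/2+\varepsilon}$ with superpolynomially small probability \cite[Lecture~22]{TB}.

Sankar \cite{Sankar} proved that $\gf(A)\le n^{O(\log n)}$ with high probability. The first polynomial bound is due to Huang and Tikhomirov \cite{HT}. They showed that for $p\ge1$, $t\ge Cp^2$ and $n$ large in terms of $p$, the growth factor exceeds $n^t$ with probability at most $5n^{-pt}$. Their main theorem transfers an estimate of this form to $\hat\gf(A)$, and states that the computed permutation is the exact one with probability at least $1-\uu^{1/8}n^{C}$.

Trefethen's conjecture was recently settled by Urschel \cite{Urschel}, who proved that for every $\alpha>0$,
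\begin{equation}\label{eq:urschel}
\Prob\big\{\gf(A)>\sqrt n\,e^{C_\alpha\sqrt{\log n}}\big\}<n^{-\alpha},\qquad n\ge n_\alpha.
\end{equation}
(His numerator is the largest entry of $U$. The case of the corner entry $U_{n,n}$ was treated by Trefethen \cite{Trefethen}.) In the opposite direction, Spielman and Yu \cite{SY} showed that
\begin{equation}\label{eq:sy}
\Prob\big\{\gf(A)\ge t\sqrt n\big\}\ge\exp\big(-710\,\log^2t\,\log n\big)
\end{equation}
for $t$ between $100\log n$ and a quantity exponential in $n$. In particular, the tail is not exponential.

\medskip

These results determine the typical growth factor up to a factor $e^{O(\sqrt{\log n})}$, and leave a gap of a factor $\log n$ in the exponent of the tail. Our main theorem closes both gaps.

\begin{theoremA}\label{thm:A}
There are universal constants $C,c>0$ with the following property. Let $n\ge2$ and let $A$ be an $n\times n$ matrix with i.i.d.\ standard Gaussian entries. Then:
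\begin{itemize}
\item[(i)] For all $t\ge2$,
$$\Prob\big\{\gf(A)\ge t\sqrt{n/\log n}\big\}\le C\exp(-c\log^2t).$$
\item[(ii)] For every $\theta\in(1,2)$ there are $C_\theta,n_\theta$ such that, if $n\ge n_\theta$ and $2\le t\le\theta^n$,
$$\Prob\big\{\gf(A)\ge t\sqrt{n/\log n}\big\}\ge\exp(-C_\theta\log^2t).$$
\item[(iii)] $\Prob\big\{\gf(A)\le c\sqrt{n/\log n}\big\}\le2n^{-2}$.
\end{itemize}
\end{theoremA}

The proofs of (ii) and (iii) use only the diagonal of $U$, so the theorem also holds with $\max_{i,j}|U_{i,j}|$ in place of $M(A)$. Since $\gf(A)\le2^{n-1}$, the range in (ii) cannot be extended to $\theta=2$. Part (i) contains \eqref{eq:urschel}, and part (ii) improves the exponent in \eqref{eq:sy} by a factor of order $\log n$. We make no attempt to optimize the constants, and those produced by the proof are far from realistic.

Theorem~\ref{thm:A} shows that $\Exp\,\gf(A)$ is of order $\sqrt{n/\log n}$. On the basis of experiments, Urschel \cite{Urschel} raised the possibility that $\gf(A)/\sqrt n$ converges to a constant. It does, and the constant is zero. Under the correct normalization there is no concentration: the variables $\gf(A)\sqrt{\log n/n}$ are tight, and every limit law has unbounded support.

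\medskip

Our second result carries the estimate over to floating point arithmetic. We assume that there is no underflow or overflow, so that the initial rounding and each operation have relative error at most $\uu$.

\begin{theoremA}\label{thm:B}
There are universal constants $C,c>0$ such that, for $A$ as above, there is an event $\Event_{\rm fl}$ of probability at least $1-\uu\,n^C$ on which floating point GEPP applied to ${\rm fl}(A)$ meets no zero pivot, selects the rows $i_1,\dots,i_n$ of exact arithmetic, and satisfies $\frac12\gf(A)\le\hat\gf(A)\le\frac32\gf(A)$. In particular, if $\uu\,n^C\le1/2$, then
$$
\Prob\big\{\hat\gf(A)\ge t\sqrt{n/\log n}\;\big|\;\Event_{\rm fl}\big\}\le C\exp(-c\log^2t),\qquad t\ge2.
$$
\end{theoremA}

Huang and Tikhomirov \cite[Section~8]{HT} asked whether their $\uu^{1/8}$ can be replaced by $\uu^{1-o(1)}$. The first power of $\uu$ is optimal. Already for $n=2$, the two entries of the first column are rounded to the same number with probability of order $\uu$, and then any tie-breaking rule errs half of the time.

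\bigskip

{\it Notation.} The letters $C,c$ denote positive universal constants which may change from line to line.

\medskip

\begin{tabular}{cp{0.78\textwidth}}
$[n]$, $[k,n]$ & the sets $\{1,\dots,n\}$ and $\{k,\dots,n\}$\\
$B_{I,J}$ & the submatrix of $B$ with rows in $I$ and columns in $J$\\
$\R^h$ & the span of $e_1,\dots,e_h$ in $\R^n$\\
$\|\cdot\|$, $\|\cdot\|_{HS}$ & the Euclidean or operator norm, and the Hilbert--Schmidt norm\\
$P_E$ & the orthogonal projection onto a subspace $E$\\
$\gamma$, $\gamma_E$, $\gamma_1$ & the standard Gaussian measures on $\R^n$, on $E\subset\R^n$, and on $\R$
\end{tabular}

\section{Outline of the proof}

Until Section~\ref{s:fl} the arithmetic is exact. We discard the null event on which a square submatrix of $A$ is singular or a tie occurs. Put $I_k:=\{i_1,\dots,i_k\}$. The Schur complement formula gives
\begin{equation}\label{eq:W}
S_k=W_k\,A_{[n],[k,n]},
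\end{equation}
where the $J_k\times[n]$ matrix $W_k$ has blocks
$$
(W_k)_{J_k,J_k}=\Id,\qquad (W_k)_{J_k,I_{k-1}}=-A_{J_k,[k-1]}(A_{I_{k-1},[k-1]})^{-1}.
$$
This matrix is determined by the first $k-1$ columns of $A$. Given these columns, the $m_k$ columns of $S_k$ are therefore i.i.d.\ $N(0,W_kW_k^\top)$. The largest absolute value in the first of them is $|U_{k,k}|$, so
\begin{equation}\label{eq:pivots}
\Prob\{M(A)>x\}\le\sum_{h=1}^nm_h\,\Prob\{|U_{h,h}|>x\},\qquad x>0.
\end{equation}

We study the pivots through the rows of the original matrix. Let $a_1,\dots,a_n$ be the rows of $A$, and let $r_k:=a_{i_k}$ be the $k$-th {\it pivot row}. For $0\le k<h\le n$ define the $(h-k)$-dimensional space
$$
N_{k,h}:=\{x\in\R^h:\ \ip{r_j}{x}=0\mbox{ for all }j\le k\}.
$$
Let $v_k$ be the unit vector in $N_{k-1,k}$ with $\ip{e_k}{v_k}>0$, called the $k$-th {\it normal}, and put $z_k:=|\ip{r_k}{v_k}|$. Then $(S_k)_{i,k}=\ip{a_i}{v_k}/\ip{e_k}{v_k}$. Thus $i_k$ maximizes $|\ip{a_i}{v_k}|$ over $J_k$, and
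\begin{equation}\label{eq:Ukk}
|U_{k,k}|=z_k/\ip{e_k}{v_k}.
\end{equation}

One identity is used repeatedly. Let $1\le k<h$ and $N:=N_{k-1,h}$. Take vectors whose projections onto $N$ form a basis of a subspace $F$, and let $\Gamma$ and $\Gamma'$ be the Gram matrices of their projections onto $N$ and $N_{k,h}$. Since $N_{k,h}$ is the orthogonal complement of $P_Nr_k$ in $N$, the matrix $\Gamma'$ is a rank one update of $\Gamma$, and
\begin{equation}\label{eq:gram}
\det\Gamma'=\det\Gamma\cdot\Big(1-\frac{\|P_Fr_k\|^2}{\|P_Nr_k\|^2}\Big).
\end{equation}

\subsection{Earlier arguments}

The upper bounds in \cite{Sankar,HT,Urschel} estimate singular values of blocks of the partially eliminated matrix, passing from one scale to the next. The difficulty is that the pivot rows are selected adaptively. The rows not yet selected are Gaussian vectors conditioned on a random symmetric polytope \cite[Section~4]{HT}, and such vectors are sub-Gaussian, a fact used in \cite{Urschel}. We rely on both observations.

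A tail bound $\exp(-c\log^2t)$ for each pivot does not by itself improve on \eqref{eq:urschel}, because the sum in \eqref{eq:pivots} then costs a factor $e^{C\sqrt{\log n}}$. To do better, we determine the law of the pivot row up to a small error.

\subsection{High-level structure of the proof}

{\bf The pivot rows are almost Gaussian.}
Without the conditioning, $z_k$ would be close to $\sqrt{2\log m_k}$ and $r_k$ would be standard Gaussian in the directions orthogonal to $v_k$. In Section~\ref{s:poly} we show that this remains nearly true if the earlier normals are weakly correlated. In Section~\ref{s:decor} we show, conversely, that almost Gaussian pivot rows make the later normals weakly correlated with the earlier ones. The two implications form an induction.

\medskip

{\bf The typical size of a pivot.}
Applied to the single vector $e_h$, identity \eqref{eq:gram} writes $\ip{e_h}{v_h}^{-2}$ as a product whose $k$-th factor is about $1+1/(h-k+z_k^2)$. The product is $O(n/\log m_h)$, and the logarithm cancels against $z_h^2$ in \eqref{eq:Ukk}. Hence $|U_{h,h}|=O(\sqrt n)$ outside an event of probability $O(m_h^{-4})$, which is summable in \eqref{eq:pivots}. The factor $1/\sqrt{\log n}$ in Theorem~\ref{thm:A} comes from the denominator of $\gf(A)$.

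\medskip

{\bf Large deviations.}
For the upper bound on the tail we apply \eqref{eq:gram} to many coordinate vectors at once, and reduce their number by an exact moment identity. The last $O(\log t)$ steps are handled by the doubling bound. The combination of this bound with a random rotation of the unprocessed columns appears in Trefethen's treatment of $U_{n,n}$ \cite{Trefethen}.

For the lower bound we follow Spielman and Yu \cite{SY} in forcing growth during the last $d\asymp\log t$ steps and in comparing the active matrix with an isotropic one through the determinant of its covariance. We reduce the cost to $e^{-O(d^2)}$ by a sharp bound on the diagonal of the inverse covariance and a direct volume computation.

\section{Random polytopes, and the law of the pivot rows}\label{s:poly}

Let $\F_k$ be the $\sigma$-field generated by $i_1,\dots,i_k$ and $r_1,\dots,r_k$. The space $N_{k-1,h}$ and the vector $v_k$ are $\F_{k-1}$-measurable. Define $K_0:=\R^n$,
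$$
K_k:=\{x\in\R^n:\ |\ip{x}{v_j}|\le z_j\mbox{ for all }j\le k\},\qquad\mu_k:=\gamma(\,\cdot\mid K_{k-1}),
$$
and $\Phi_k(s):=\mu_k\{x:|\ip{x}{v_k}|\le s\}$. The first assertion of the next lemma is from \cite[Section~4]{HT}.

\begin{lemma}\label{lem:law}
Given $\F_{k-1}$, the rows $a_i$, $i\in J_k$, are independent with law $\mu_k$. The row $r_k$ has conditional density $m_k\Phi_k(|\ip{x}{v_k}|)^{m_k-1}$ with respect to $\mu_k$. The ratio $\gamma(K_k)/\gamma(K_{k-1})=\Phi_k(z_k)$ is conditionally distributed as the maximum of $m_k$ independent uniform variables on $[0,1]$.
\end{lemma}
\begin{proof}
The first assertion is clear for $k=1$. If it holds for $k$, then $r_k$ is the one among $m_k$ independent samples from $\mu_k$ with the largest $|\ip{\cdot}{v_k}|$, which gives the other two assertions. Given $i_k$ and $r_k$, the remaining samples are independent and conditioned on $|\ip{\cdot}{v_k}|\le z_k$. This is the first assertion for $k+1$.
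\end{proof}

For a subspace $E$, the projection of $\mu_k$ onto $E$ has density
$$
\psi_{k,E}(y):=\gamma_{E^\perp}(K_{k-1}-y)/\gamma(K_{k-1}),\qquad y\in E,
$$
with respect to $\gamma_E$. Marginals of log-concave functions are log-concave \cite{Prekopa}, so $\psi_{k,E}$ is even and log-concave. It is therefore nonincreasing along rays, and $\max\psi_{k,E}=\psi_{k,E}(0)\ge1$. In polar coordinates this gives $\mu_k\{\|P_Ex\|>s\}\le\gamma\{\|P_Ex\|>s\}$ for all $s$. Since $\Exp e^{\chi_d^2/4}\le e^{d/2}$, a union bound shows that for $\F_{k-1}$-measurable $E$ and $x\ge0$,
\begin{equation}\label{eq:norm}
\Prob\Big\{\max_{i\in J_k}\|P_Ea_i\|^2>2\dim E+4\log m_k+4x\;\Big|\;\F_{k-1}\Big\}\le e^{-x}.
\end{equation}

We fix the constants
$$
\varepsilon_0:=10^{-4},\qquad\varepsilon:=\varepsilon_0^2/8,\qquad\kappa:=\varepsilon/15000,\qquad\eta:=\kappa/20,\qquad\delta:=\eta^2/2,
$$
and a universal constant $m_*$ which is sufficiently large in terms of them.

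\begin{defi}\label{def:good}
Let $\Event_k$ be the event that
\begin{itemize}
\item $z_j\ge(1-\eta)\sqrt{2\log m_j}$ for all $j<k$;
\item $|\ip{v_i}{v_j}|\le1-\varepsilon_0$ for all $i<j\le k$;
\item $|\ip{v_i}{v_j}|\le m_i^{-\kappa}$ for all $i<j\le k$ with $j-i\ge m_i^{\varepsilon}$.
\end{itemize}
\end{defi}

The events $\Event_k$ decrease in $k$, and $\Event_1$ is the whole space. Each $\Event_k$ belongs to $\F_{k-1}$ and depends only on the first $k$ columns of $A$. The main result of this section is the following.

\begin{prop}\label{prop:gauss}
Assume that $m:=m_k\ge m_*$. Almost everywhere on $\Event_k$:
\begin{itemize}
\item[(a)] $\psi_{k,E}\le\exp(m^{-\delta}\dim E)$ for every subspace $E$.
\item[(b)] $\Prob\{z_k<(1-\eta)\sqrt{2\log m}\mid\F_{k-1}\}\le\exp(-m^\eta)$.
\item[(c)] There is a probability measure $\pi$ on $\R$, determined by $\F_{k-1}$, such that for every nonzero $\F_{k-1}$-measurable subspace $E\perp v_k$, the conditional law of $(\ip{r_k}{v_k},P_Er_k)$ given $\F_{k-1}$ is at most $\exp(m^{-\delta}\dim E)\cdot\pi\otimes\gamma_E$.
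\end{itemize}
\end{prop}

The proof compares parallel sections of $K_{k-1}$, one slab at a time, in the spirit of \v{S}id\'ak's inequality \cite{Sidak}. For $y\in\R^n$ write $b_j(y):=|\ip{v_j}{y}|$ and
$$
\Delta(y):=\sum_{j<k}b_j(y)\exp\big(-(z_j-b_j(y))^2/2\big).
$$

\begin{lemma}\label{lem:shift}
Let $H$ be a subspace, and let $y$ satisfy $z_j-b_j(y)\ge1$ for all $j<k$. Then
$$\gamma_H(K_{k-1}-y)\ge(1-2\Delta(y))\,\gamma_H(K_{k-1}).$$
\end{lemma}
\begin{proof}
Write $K:=K_{k-1}$ and $b_j:=b_j(y)$, and let $G$ have law $\gamma_H$. If $G\in K$ and $G+y\notin K$, then $z_j-b_j<|\ip{v_j}{G}|\le z_j$ for some $j<k$. Fix $j$. The variable $X:=\ip{v_j}{G}$ is centered Gaussian with variance at most one, and we may assume that the variance is positive. The function $x\mapsto\Prob\{G\in K\mid X=x\}$ is even and log-concave, hence nonincreasing in $|x|$. Comparing with its value at $z_j-b_j\ge1$, we get
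$$
\frac{\Prob\{G\in K,\ z_j-b_j<|X|\le z_j\}}{\Prob\{G\in K\}}\le\frac{\Prob\{z_j-b_j<|X|\le z_j\}}{\Prob\{|X|\le1\}}\le2b_j\,e^{-(z_j-b_j)^2/2}.
$$
In the last step we used that $\Prob\{|X|\le1\}\ge2/3$, and that on $[1,\infty)$ the density of $X$ is at most the standard Gaussian density. Summing over $j$ proves the lemma.
\end{proof}

The event $\Event_k$ is designed to make $\Delta$ small. The verification is a computation, given in the Appendix.

\begin{lemma}\label{lem:Delta}
Assume that $m:=m_k\ge m_*$ and that $\Event_k$ holds. Suppose that either
\begin{itemize}
\item[(1)] $\|y\|\le\eta\sqrt{2\log m}$, or
\item[(2)] $y=sv_k$ with $|s|\le s_*:=(1+\eta)\sqrt{2\log m}$.
\end{itemize}
Then $z_j-b_j(y)\ge1$ for all $j<k$, and $\Delta(y)\le m^{-\kappa/4}$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:gauss}]
Write $K:=K_{k-1}$.

(a) Let $H$ be a subspace and $f\perp H$ a unit vector. By Lemma~\ref{lem:shift} and case (1) of Lemma~\ref{lem:Delta},
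$$
\gamma_{H\oplus\R f}(K)=\int\gamma_H(K-sf)\,d\gamma_1(s)\ge(1-m^{-\eta^2})(1-2m^{-\kappa/4})\,\gamma_H(K)\ge e^{-m^{-\delta}/3}\,\gamma_H(K).
$$
Starting from $H=E^\perp$ and adding the vectors of an orthonormal basis of $E$ one by one, we obtain
\begin{equation}\label{eq:psi}
\psi_{k,E}\le\psi_{k,E}(0)\le\exp(m^{-\delta}\dim E/3).
\end{equation}

(b) Let $\psi(s):=\psi_{k,\R v_k}(sv_k)$. Lemma~\ref{lem:shift} with $H=v_k^\perp$, case (2) of Lemma~\ref{lem:Delta}, and $\psi(0)\ge1$ give
\begin{equation}\label{eq:psilow}
\psi(s)\ge1-2m^{-\kappa/4},\qquad|s|\le s_*.
\end{equation}
For $z:=(1-\eta)\sqrt{2\log m}$ it follows that $1-\Phi_k(z)\ge\frac12\gamma_1\{z<|s|\le z+1\}\ge m^{-1+\eta}$. The probability in question is $\Phi_k(z)^m\le\exp(-m^\eta)$.

(c) Put $w(s):=m\Phi_k(|s|)^{m-1}$ and $\Lambda:=\int w\,d\gamma_1$. By Lemma~\ref{lem:law}, $\int w\psi\,d\gamma_1=1$. Using \eqref{eq:psilow} for $|s|\le s_*$ and $w\le m$ elsewhere,
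$$
\Lambda\le(1-2m^{-\kappa/4})^{-1}+m\,e^{-s_*^2/2}\le e^{m^{-\delta}/3}.
$$
Let $\pi:=\Lambda^{-1}w\gamma_1$. The density of $(\ip{r_k}{v_k},P_Er_k)$ with respect to $\pi\otimes\gamma_E$ at $(s,y)$ is $\Lambda\,\psi_{k,\R v_k\oplus E}(sv_k+y)$. By \eqref{eq:psi} it is at most $\exp(m^{-\delta}(\dim E+2)/3)\le\exp(m^{-\delta}\dim E)$.
\end{proof}

\section{A recursive argument: decorrelation of the normals}\label{s:decor}

The goal of this section is to show that the events of Definition~\ref{def:good} are likely.

\begin{prop}\label{prop:good}
For every $h\in[n]$, $\Prob(\Event_h^c)\le Cm_h^{-4}$.
\end{prop}

Fix $j<h$ and put $f_k:=P_{N_{k,h}}v_j$ for $j-1\le k\le h-1$. Then $f_{j-1}=v_j$ and $\|f_{h-1}\|=|\ip{v_j}{v_h}|$. Writing $\hat f:=f/\|f\|$, we have by \eqref{eq:gram}
\begin{equation}\label{eq:decay}
\|f_k\|^2=\|f_{k-1}\|^2\Big(1-\frac{\ip{r_k}{\hat f_{k-1}}^2}{\|P_{N_{k-1,h}}r_k\|^2}\Big),\qquad j\le k<h,
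\end{equation}
whenever $f_{k-1}\ne0$. We first show that many of these factors are noticeably smaller than one.

\begin{lemma}\label{lem:decay}
Assume that $m_h\ge m_*$. Let $\ell:=h-j+1$, and let $\ell_*$ be an integer with $100\log m_j\le\ell_*\le\ell/3$. Then
$$
\Prob\Big(\Event_{h-1}\cap\big\{|\ip{v_j}{v_h}|>(\ell_*/\ell)^{1/7200}\big\}\Big)\le m_j^{-6}.
$$
\end{lemma}
\begin{proof}
We claim that on $\Event_k$, $k<h$, every $\F_{k-1}$-measurable unit vector $f$ satisfies
\begin{equation}\label{eq:anti}
\Prob\{|\ip{r_k}{f}|<1/10\mid\F_{k-1}\}\le1/4.
\end{equation}
Write $f=\alpha v_k+\beta w$ with a unit vector $w\perp v_k$. If $|\beta|\ge1/2$, Proposition~\ref{prop:gauss}(c) with $E=\R w$ bounds the probability by $0.16\exp(m_k^{-\delta})\le 1/4$. If $|\beta|<1/2$, the event forces $z_k<10$ or $|\ip{r_k}{w}|>10$. By parts (b) and (c) of the proposition, this has probability less than $1/4$.

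Now consider the steps $k$ for which $d_k:=\dim N_{k-1,h}=h-k+1$ lies in $[\ell_*,\ell]$. For these, $d_k\ge\max(2,\log m_k)$, so \eqref{eq:norm} gives $\|P_{N_{k-1,h}}r_k\|^2\le9d_k$ with conditional probability at least $3/4$. Let $\xi_k$ be the indicator of the event that $\Event_k$ fails or
$$
\|f_k\|^2\le\|f_{k-1}\|^2\big(1-1/(900d_k)\big).
$$
It is $\F_k$-measurable, and $\Exp[\xi_k\mid\F_{k-1}]\ge1/2$ by \eqref{eq:decay} and \eqref{eq:anti}. Put $T:=\sum_k1/d_k\ge\log(\ell/\ell_*)\ge1$, and note that $\sum_kd_k^{-2}\le2/\ell_*$. By the Azuma--Hoeffding inequality,
$$
\Prob\Big\{\sum_k\xi_k/d_k<T/4\Big\}\le\exp\Big(-\frac{2(T/4)^2}{2/\ell_*}\Big)\le e^{-\ell_*/16}\le m_j^{-6}.
$$
Outside this event and on $\Event_{h-1}$, we have $\ip{v_j}{v_h}^2\le e^{-T/3600}\le(\ell_*/\ell)^{1/3600}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:good}]
We may assume that $m_h\ge m_*$ and $h\ge2$. We estimate $\Prob(\Event_{h-1}\setminus\Event_h)$. By Proposition~\ref{prop:gauss}(b), the condition on $z_{h-1}$ contributes at most $\exp(-m_h^\eta)$, and we assume from now on that it holds. Fix $j<h$ and let $\ell:=h-j+1$. In each of the following three statements, the exceptional part of $\Event_{h-1}$ has probability at most $m_j^{-6}$.
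\begin{itemize}
\item If $\ell<400\log m_j$, then $\|P_{N_{j-1,h}}r_j\|^2\le828\log m_j$ by \eqref{eq:norm}, while $z_j^2\ge\log m_j$. The step $k=j$ of \eqref{eq:decay} gives $\ip{v_j}{v_h}^2\le1-1/828$, so $|\ip{v_j}{v_h}|\le1-\varepsilon_0$.
\item If $\ell\ge400\log m_j$, then Lemma~\ref{lem:decay} with $\ell_*=\lfloor\ell/3\rfloor$ gives $|\ip{v_j}{v_h}|\le3^{-1/7200}\le1-\varepsilon_0$.
\item If $\ell\ge m_j^\varepsilon$, then Lemma~\ref{lem:decay} with $\ell_*=\lfloor\sqrt\ell\rfloor$ gives $|\ip{v_j}{v_h}|\le\ell^{-1/14400}\le m_j^{-\kappa}$.
\end{itemize}
Therefore
$$\Prob(\Event_{h-1}\setminus\Event_h)\le\exp(-m_h^\eta)+2\sum_{j<h}m_j^{-6}\le Cm_h^{-5}.$$
The same estimate holds for every index between $2$ and $h$, and summing these estimates proves the proposition.
\end{proof}

\section{The pivots and the growth factor in exact arithmetic}

\subsection{The typical size of a pivot}

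\begin{prop}\label{prop:typ}
For every $h\in[n]$, $\Prob\{|U_{h,h}|>C\sqrt n\}\le Cm_h^{-4}$.
\end{prop}
\begin{proof}
We may assume that $m_h\ge m_*$. Put $a:=\log m_h$.

\medskip

{\bf A product formula.}
Let $f_k:=P_{N_{k,h}}e_h$ for $0\le k<h$, so that $f_0=e_h$ and $\|f_{h-1}\|=\ip{e_h}{v_h}$. For $1\le k<h$ the normal $v_k$ lies in $N_{k-1,h}\cap\R^k$, and therefore
$$\ip{f_{k-1}}{v_k}=\ip{e_h}{v_k}=0.$$
Let $X_k:=\ip{r_k}{f_{k-1}}/\|f_{k-1}\|$. Let $Y_k$ be the projection of $r_k$ onto the orthogonal complement of $\{v_k,f_{k-1}\}$ in $N_{k-1,h}$, a space of dimension $h-k-1$. Then $\|P_{N_{k-1,h}}r_k\|^2=z_k^2+X_k^2+\|Y_k\|^2$, and \eqref{eq:gram} yields
\begin{equation}\label{eq:product}
\ip{e_h}{v_h}^{-2}=\prod_{k<h}\Big(1+\frac{X_k^2}{z_k^2+\|Y_k\|^2}\Big).
\end{equation}
Proposition~\ref{prop:gauss}(c) applies to both $X_k$ and $Y_k$.

\medskip

{\bf The denominators.}
For $k<h$ write $d:=h-k$ and define
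\begin{equation}\label{eq:omega}
\omega_k:=\begin{cases}a,&d\le1000a,\\ d-1-2d\,m_k^{-\delta/2}-2\sqrt{5d\log m_k},&d>1000a.\end{cases}
\end{equation}
Elementary estimates (Lemma~\ref{lem:sums} in the Appendix) show that $\omega_k\ge a$ and
\begin{equation}\label{eq:sums}
\sum_{k<h}\frac1{\omega_k}\Big(1+4m_k^{-\delta}+\frac a{\omega_k}\Big)\le\log\frac na+C_1
\end{equation}
for a universal constant $C_1$. On $\Event_h$ we have $z_k^2\ge a$ for all $k<h$. For $d>1000a$ we use the bound $\Prob\{\chi^2_{q}\le q-2\sqrt{qx}\}\le e^{-x}$ from \cite[Lemma~1]{LM}, with $q=d-1$ and $x=dm_k^{-\delta}+5\log m_k$. Together with Proposition~\ref{prop:gauss}(c) it gives
$$\Prob\big(\Event_k\cap\{\|Y_k\|^2<\omega_k\}\big)\le m_k^{-5}.$$
Hence, by Proposition~\ref{prop:good}, with probability at least $1-Cm_h^{-4}$ the event $\Event_h$ holds and $z_k^2+\|Y_k\|^2\ge\omega_k$ for all $k<h$.

\medskip

{\bf The numerators.}
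For $0\le s\le1/4$ we have $(1-2s)^{-1/2}-1\le s+3s^2$. Apply Proposition~\ref{prop:gauss}(c) to the nonnegative function $e^{sx^2}-1$. On $\Event_k$ this gives
$$
\Exp\big[e^{sX_k^2}\mid\F_{k-1}\big]\le1+(1+2m_k^{-\delta})(s+3s^2)\le\exp\big(s(1+4m_k^{-\delta}+3s)\big).
$$
Take $s=a/(4\omega_k)$ at step $k$, and put $Z:=\sum_{k<h}{\bf 1}_{\Event_k}X_k^2/\omega_k$. Successive conditioning and \eqref{eq:sums} give
$$\Exp e^{aZ/4}\le\exp\Big(\frac a4\Big(\log\frac na+C_1\Big)\Big).$$
By Markov's inequality, $Z\le\log(n/a)+C_1+16$ with probability at least $1-m_h^{-4}$.

\medskip

Combining these bounds with \eqref{eq:product}, we get $\ip{e_h}{v_h}^{-2}\le e^Z\le Cn/a$ with probability at least $1-Cm_h^{-4}$. By \eqref{eq:norm}, $z_h^2\le2+20a$ with probability at least $1-m_h^{-4}$. The result follows from \eqref{eq:Ukk}.
\end{proof}

\subsection{Large deviations of a pivot}

\begin{prop}\label{prop:ld}
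There are universal constants $C,D_0$ such that for every integer $D\ge D_0$ and every $h\in[n]$ with $m_h\le e^{D^2}$,
$$\Prob\{|U_{h,h}|>e^{CD}\sqrt n\}\le Ce^{-D^2}.$$
\end{prop}

Fix $h$. For $k\ge0$ and $j\ge1$ with $k+j\le h$, let $\Gamma_{k,j}$ be the Gram matrix of the projections of $e_{h-j+1},\dots,e_h$ onto $N_{k,h}$. It is invertible because $A_{I_k,[k]}$ is. Put
$$Q_{k,j}:=(\det\Gamma_{k,j})^{-1/j},$$
so that $Q_{0,j}=1$. The next two lemmas allow us to decrease $j$ and to increase $k$.

\begin{lemma}\label{lem:rot}
Let $1\le i\le j\le h-k$ and $0<p\le ij/2$, and let $\Omega$ be an event determined by the first $k$ columns of $A$. Then $\Exp\,Q_{k,i}^p{\bf 1}_\Omega\le\Exp\,Q_{k,j}^p{\bf 1}_\Omega$.
\end{lemma}
\begin{proof}
Multiply the block of columns $[h-j+1,h]$ of $A$ on the right by an independent Haar orthogonal $j\times j$ matrix $O$. This preserves the law of $A$. It does not affect the first $k$ columns, hence neither $\Omega$ nor $i_1,\dots,i_k$. It replaces $\Gamma:=\Gamma_{k,j}$ by $O^\top\Gamma O$, and so replaces $\Gamma_{k,i}$ by $V^\top\Gamma V$, where $V$ is a uniformly distributed $j\times i$ matrix with orthonormal columns.

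For positive definite $\Gamma$, the function $(\det\Gamma)^{i/2}\det(V^\top\Gamma V)^{-j/2}$ is a probability density with respect to the law of $V$; it is the matrix angular central Gaussian density \cite{Chikuse}. Thus the average of $Q_{k,i}^{ij/2}$ over $O$ equals $Q_{k,j}^{ij/2}$. Jensen's inequality with exponent $2p/(ij)\le1$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:row}
Let $1\le k<h$, $N:=N_{k-1,h}$, $d:=h-k+1$, $1\le j\le d/6$ and $0<p\le j^2$. On the event $\{m_k\psi_{k,N}(0)\le e^{\lambda}\}$,
$$
\Exp\big[Q_{k,j}^p\mid\F_{k-1}\big]\le Q_{k-1,j}^p\,\exp\Big(p\Big(\frac1d+\frac{6j}{d^2}+\frac\lambda{j^2}\Big)\Big).
$$
\end{lemma}
\begin{proof}
By \eqref{eq:gram}, $Q_{k,j}=Q_{k-1,j}\,\beta^{-1/j}$, where $\beta=1-\|P_Fr_k\|^2/\|P_Nr_k\|^2$ and $F\subset N$ is an $\F_{k-1}$-measurable subspace of dimension $j$. If $P_Nr_k$ had law $\gamma_N$, then $\beta$ would have the ${\rm Beta}(\frac{d-j}2,\frac j2)$ distribution, whose moment of order $-j$ is
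$$
\prod_{l=1}^j\frac{d-2l}{d-j-2l}\le\exp\Big(\frac{j^2}{d-3j}\Big)\le\exp\Big(j^2\Big(\frac1d+\frac{6j}{d^2}\Big)\Big).
$$
By Lemma~\ref{lem:law}, the actual conditional law of $P_Nr_k$ is at most $e^\lambda\gamma_N$. It remains to use $\Exp[\beta^{-p/j}\mid\F_{k-1}]\le\Exp[\beta^{-j}\mid\F_{k-1}]^{p/j^2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ld}]
Let $k_0:=\max(0,h-D)$ and $f:=P_{N_{k_0,h}}e_h$, so that $\|f\|^{-2}=Q_{k_0,1}$.

\medskip

{\bf The last $D$ steps.}
The vector $y:=f/\|f\|^2$ lies in $\R^h$ and has $h$-th coordinate $1$. Replacing the $h$-th column of $A$ by $Ay$ adds to it a combination of earlier columns, and so does not change $U_{h,h}$. The new column vanishes on $I_{k_0}$, so the first $k_0$ steps leave it unchanged. Each of the remaining steps before step $h$ at most doubles its largest entry. Hence
$$
|U_{h,h}|\le2^D\,Q_{k_0,1}^{1/2}\,\max_{i\in J_{k_0+1}}|\ip{a_i}{f}|/\|f\|.
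$$
Since $m_{k_0+1}\le2e^{D^2}$, inequality \eqref{eq:norm} shows that $\max_i|\ip{a_i}{f}|/\|f\|\le3D$ with probability at least $1-e^{-D^2}$. It is therefore enough to prove
\begin{equation}\label{eq:Qgoal}
\Prob\{Q_{k_0,1}>e^{CD}n\}\le Ce^{-D^2}.
\end{equation}
This is trivial if $k_0=0$, so we assume $h>D$.

\medskip

{\bf Defining good events.}
Let $R:=\lceil e^{D^2}\rceil$, which is at least $m_*$ if $D_0$ is large. Let $k_1:=\max(1,n-R+1)$, so that $m_{k_1}=\min(n,R)$. Put $\Theta_k:=\gamma(K_{k_1-1})/\gamma(K_k)$ for $k\ge k_1$, and $\Theta_k:=1$ for $k<k_1$. By Lemma~\ref{lem:law}, for $k<n$,
$$\Exp\,\Theta_k=\prod_{l=k_1}^k\frac{m_l}{m_l-1}\le R.$$
For $1\le k\le k_0$ define
$$\Omega_k:=\Event_{\min(k,k_1)}\cap\{\Theta_{k-1}\le R^2\},$$
and let $\Omega_0$ be the whole space. These events decrease in $k$. Each $\Omega_k$, $k\ge1$, belongs to $\F_{k-1}$ and is determined by the first $k$ columns. If $k_1>1$ then $m_{k_1}=R$, and if $k_1=1$ then $\Event_{k_1}$ is the whole space. So Proposition~\ref{prop:good} and Markov's inequality give $\Prob(\Omega_{k_0}^c)\le Ce^{-D^2}$.

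Let $N:=N_{k-1,h}$ and $d:=h-k+1\le m_k$. We claim that on $\Omega_k$,
$$\psi_{k,N}(0)\le R^2\exp(d^{1-\delta}).$$
For $k<k_1$ this follows from Proposition~\ref{prop:gauss}(a). For $k\ge k_1$, the inclusion $K_{k-1}\subset K_{k_1-1}$ gives $\psi_{k,N}(0)\le\Theta_{k-1}\psi_{k_1,N}(0)$. The last factor equals one if $k_1=1$. Otherwise it is at most $\exp(dR^{-\delta})\le\exp(d^{1-\delta})$, by Proposition~\ref{prop:gauss}(a) and $d\le m_k\le R$. This proves the claim. Since $m_k\le m_hd\le Rd$, Lemma~\ref{lem:row} applies on $\Omega_k$ with
$$\lambda=4D^2+2d^{1-\delta}.$$

\medskip

{\bf The iteration.}
For $d\ge D$ put $j(d):=\lfloor D^{\delta/4}d^{1-\delta/4}/6\rfloor$, and let $p:=D/24$. The function $j$ is nondecreasing, and
$$2p\le D^{\delta/4}d^{1-\delta/4}/12\le j(d)\le d/6.$$
Let $x_k:=\Exp\,Q_{k,j(h-k)}^p{\bf 1}_{\Omega_k}$ for $0\le k\le k_0$, so that $x_0=1$. At step $k$, with $d=h-k+1$, we apply Lemma~\ref{lem:rot} to replace $j(d-1)$ by $j(d)$, and then Lemma~\ref{lem:row}. This gives
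$$
x_k\le x_{k-1}\exp\Big(p\Big(\frac1d+\frac{6j(d)}{d^2}+\frac{4D^2+2d^{1-\delta}}{j(d)^2}\Big)\Big).
$$
The two-sided bound on $j(d)$ implies
$$
\sum_{d>D}\frac{j(d)}{d^2}\le C,\qquad\sum_{d>D}\frac{1}{j(d)^2}\le\frac CD,\qquad\sum_{d>D}\frac{d^{1-\delta}}{j(d)^2}\le C.
$$
Hence $x_{k_0}\le(e^{CD}n)^p$. A last application of Lemma~\ref{lem:rot}, with $i=1$, gives $\Exp\,Q_{k_0,1}^p{\bf 1}_{\Omega_{k_0}}\le(e^{CD}n)^p$. Since $e^{-24Dp}=e^{-D^2}$, Markov's inequality proves \eqref{eq:Qgoal}.
\end{proof}

\subsection{Estimating the growth factor}

\begin{cor}\label{cor:M}
For all $t\ge1$, $\Prob\{M(A)\ge t\sqrt n\}\le C\exp(-c\log^2t)$.
\end{cor}
\begin{proof}
Let $D\ge D_0$. In \eqref{eq:pivots}, use Proposition~\ref{prop:ld} when $m_h\le e^{D^2/4}$ and Proposition~\ref{prop:typ} otherwise. For a large enough $C$,
$$
\Prob\{M(A)>e^{CD}\sqrt n\}\le C\sum_{m\le e^{D^2/4}}m\,e^{-D^2}+C\sum_{m>e^{D^2/4}}m^{-3}\le C'e^{-D^2/2}.
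$$
For large $t$, take $D$ to be the largest integer with $e^{CD}<t$. Bounded values of $t$ are absorbed in the constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(i)]
Since $\gf(A)\le2^{n-1}$, we may assume that $t\le2^n$. If $\gf(A)\ge t\sqrt{n/\log n}$, then $M(A)\ge\sqrt{tn}$ or $\max_{i,j}|A_{i,j}|\le\sqrt{(\log n)/t}$. The first event is covered by Corollary~\ref{cor:M}. The second has probability at most $2^{-n^2}$ if $t\ge4\log n$, and at most $\gamma_1\{|s|\le\sqrt{\log n}\}^{n^2}\le e^{-cn}$ if $t<4\log n$. In both cases this is at most $C\exp(-c\log^2t)$.
\end{proof}

\section{Lower bounds on the growth factor}

If $G$ is a $d\times d$ standard Gaussian matrix, then $|\det G|$ is distributed as a product of independent variables $\chi_1,\dots,\chi_d$. Since $\Exp\chi_i^{-1/2}\le Ci^{-1/4}$, Markov's inequality gives
\begin{equation}\label{eq:det}
\Prob\big\{|\det G|\le(s\sqrt d)^d\big\}\le(C\sqrt s)^d,\qquad s>0.
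\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:A}(iii)]
We have $\max_k|U_{k,k}|\ge|\det A|^{1/n}$. By \eqref{eq:det}, this exceeds $c\sqrt n$ with probability at least $1-4^{-n}\ge1-n^{-2}$. Also, $\max_{i,j}|A_{i,j}|\le3\sqrt{\log n}$ with probability at least $1-n^{-2}$.
\end{proof}

Part (ii) will follow from the next proposition.

\begin{prop}\label{prop:lower}
For every $\rho\in(1,2)$ there are $c_\rho,C_\rho>0$ such that for all $2\le d\le n$,
$$\Prob\big\{|U_{n,n}|\ge c_\rho\,\rho^d\sqrt{n/d}\big\}\ge\exp(-C_\rho d^2).$$
\end{prop}

Let $k:=n-d+1$, $S:=S_k$ and $\Sigma:=W_kW_k^\top$. Recall that, given the first $n-d$ columns of $A$, the columns of the $d\times d$ matrix $S$ are i.i.d.\ $N(0,\Sigma)$.

\begin{lemma}\label{lem:Sigma}
With probability at least $1/2$, $\max_i(\Sigma^{-1})_{i,i}\le Cd/n$ and $\det\Sigma\le(Cn/d)^d$.
\end{lemma}
\begin{proof}
For $q\in[n]$, let $\Pi^{(q)}$ be the projection onto the orthogonal complement of the first $n-q$ columns of $A$, and put $Y_q:=\max_{i\in J_{n-q+1}}\Pi^{(q)}_{i,i}$. The rows of $W_k$ form a basis of the range of $\Pi^{(d)}$, so $\Pi^{(d)}=W_k^\top\Sigma^{-1}W_k$. Restricting to $J_k$ gives $\Sigma^{-1}=\Pi^{(d)}_{J_k,J_k}$, whence $\max_i(\Sigma^{-1})_{i,i}=Y_d$.

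Let $q/2\le q'<q$, and condition on the first $n-q$ columns. The range of $\Pi^{(q')}$ is a uniformly random $q'$-dimensional subspace of the range of $\Pi^{(q)}$. So each ratio $B_i:=\Pi^{(q')}_{i,i}/\Pi^{(q)}_{i,i}$ is distributed as the squared norm of the first $q'$ coordinates of a uniform point on $S^{q-1}$. By concentration on the sphere \cite[Section~5.1]{Vershynin}, $\Prob\{B_i>q'/q+s\}\le2e^{-cqs^2}$. Now $Y_{q'}\le Y_q\max_{i\in J_{n-q+1}}B_i$, and the maximum is over $q$ indices fixed by the conditioning. Therefore
$$
\Exp Y_{q'}\le\frac{q'}q\Big(1+C\sqrt{\frac{\log q}q}\Big)\Exp Y_q.
$$
Apply this along the sequence $d,2d,4d,\dots$, ending at $n$. Since $Y_n=1$ and the product of the error factors is bounded, $\Exp Y_d\le Cd/n$. So the first inequality holds with probability at least $3/4$.

For the second, write $S=\Sigma^{1/2}G$ with $G$ standard Gaussian. Then
$$(\det\Sigma)^{1/2}|\det G|=\prod_{l\ge k}|U_{l,l}|\le M(A)^d.$$
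By Corollary~\ref{cor:M} and \eqref{eq:det}, with probability at least $3/4$ we have both $M(A)\le C\sqrt n$ and $|\det G|\ge(c\sqrt d)^d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
{\bf A set of matrices with large growth.}
Since $\sum_{l\ge1}\rho^{-l}>1$, we can choose $\tau\in(0,1/4)$ and an integer $b$ with $(1-2\tau)\sum_{l=1}^b\rho^{-l}\ge1$. Put $\beta_l:=1-2\tau$ for $1\le l\le b$, and $\beta_l:=0$ for $l>b$. Let $\mathcal S$ be the set of $d\times d$ matrices $X=[\,L'U'\;\;y\,]$ such that
\begin{itemize}
\item $L'$ is $d\times d$ unit lower triangular, with $-L'_{i,j}\in[\beta_{i-j},\beta_{i-j}+\tau/\sqrt d]$ for $i>j$;
\item $U'$ is $d\times(d-1)$ upper triangular, with $U'_{j,j}\in[\sqrt d,\sqrt d+1]$ and $|U'_{i,j}|\le1/2$ for $i<j$;
\item $y\in[1,2]^d$.
\end{itemize}
The subdiagonal entries of $L'$ are less than one in absolute value. So GEPP takes the rows of $X$ in order, and its last pivot is $((L')^{-1}y)_d$. The matrix $(L')^{-1}=\sum_{s\ge0}(\Id-L')^s$ is nonnegative and monotone in the entries of $\Id-L'$. Hence the last pivot is at least $((L')^{-1})_{d,1}\ge x_{d-1}$, where $x_0:=1$ and $x_l:=\sum_{s=1}^l\beta_sx_{l-s}$. All $x_l$ are positive, and the choice of $\tau$ and $b$ gives $x_{l}\ge c_\rho\rho^{l+1}$ by induction on $l$.

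Changing the signs of rows does not change the absolute values of the pivots. Thus, with $\lambda:=\sqrt{n/d}$, the event in the proposition holds whenever $S/\lambda\in T\mathcal S$ for some diagonal sign matrix $T$.

\medskip

{\bf Its probability.}
The map $(L',U',y)\mapsto X$ is injective. Computing column by column, its Jacobian is $\prod_{j<d}(U'_{j,j})^{d-j}\ge(\sqrt d)^{d(d-1)/2}$. The parameters range over a box of volume $(\tau/\sqrt d)^{d(d-1)/2}$. The product of these two numbers is at least $\tau^{d^2}$.

Let $\Exp'$ denote the average over uniformly distributed $T,L',U',y$. The columns of $L'$ have squared norm at most $b+2$, and the off-diagonal entries of $U'$ are independent and centered. It follows that $\Exp'\|X\|_{HS}^2\le C(b+2)d^2$.

Condition on the first $n-d$ columns of $A$, and assume the conclusion of Lemma~\ref{lem:Sigma}. The density of $S/\lambda$ at $X$ is
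$$
(2\pi)^{-d^2/2}\det(\lambda^2\Sigma^{-1})^{d/2}\exp\Big(-\frac{\lambda^2}2{\rm tr}(X^\top\Sigma^{-1}X)\Big)\ge e^{-Cd^2}\exp\Big(-\frac{\lambda^2}2{\rm tr}(X^\top\Sigma^{-1}X)\Big).
$$
Averaging over $T$ removes the off-diagonal entries of $\Sigma^{-1}$, so
$$\lambda^2\,\Exp'\,{\rm tr}(X^\top T\Sigma^{-1}TX)\le C\,\Exp'\|X\|_{HS}^2\le C'(b+2)d^2.$$
By the change of variables and Jensen's inequality, the average over $T$ of the conditional probability that $S/\lambda\in T\mathcal S$ is at least $e^{-Cd^2}\tau^{d^2}e^{-C'(b+2)d^2}$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(ii)]
Fix $\rho\in(\theta,2)$. If $C'_\rho$ is large enough, then for all $d\ge2$,
$$\Prob\Big\{\max_{i,j}|A_{i,j}|>C'_\rho\,d\sqrt{\log n}\Big\}\le n^2\exp\big(-(C'_\rho d)^2(\log n)/2\big)\le\tfrac12\exp(-C_\rho d^2).$$
So for $2\le d\le n$, with probability at least $\frac12\exp(-C_\rho d^2)$,
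$$\gf(A)\ge(c_\rho/C'_\rho)\,\rho^d\,d^{-3/2}\sqrt{n/\log n}.$$
Let $d\ge2$ be the smallest integer with $(c_\rho/C'_\rho)\rho^dd^{-3/2}\ge t$. Then $d=O_\rho(\log t)$. Moreover, $d\le n$ if $t\le\theta^n$ and $n$ is large in terms of $\theta$.
\end{proof}

\section{GEPP in floating point arithmetic}\label{s:fl}

As in \cite[Section~7]{HT}, we compare the exact matrices $S_k$ with the computed matrices $\hat S_k$ by induction. To obtain the first power of $\uu$, we use an error bound that depends on the $k$-th column only through the norm of $A$. We may assume that $\uu\le1/10$. Put
$$
H:=(1+\|A\|_{HS}^2)^{1/2},\qquad\Xi_k:=\max_{l\le k}\|W_l\|,\qquad\sigma_k:=\min\big(1,s_{\min}(A_{[n],[k-1]})\big),
$$
where $s_{\min}$ is the smallest singular value and $\sigma_1:=1$, and let
$$\Delta_k:=40\,n^2\,\uu\,\Xi_k^3H^2/\sigma_k.$$
This sequence is nondecreasing. The quantities $\Xi_k\ge1$ and $\sigma_k$ are determined by the first $k-1$ columns of $A$.

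\begin{defi}
Let $\Event_{\rm fl}$ be the event that $\Delta_n\le1$ and that, for every $k\in[n]$, the absolute values $|(S_k)_{i,k}|$, $i\in J_k$, differ from each other and from zero by more than $2\Delta_k$.
\end{defi}

\begin{lemma}\label{lem:fl}
On $\Event_{\rm fl}$, for every $k$, we have $\|\hat S_k-S_k\|\le\Delta_k$, and the computed $k$-th pivot is nonzero and lies in row $i_k$.
\end{lemma}
\begin{proof}
Assume the statement for all $l<k$. By \eqref{eq:W}, the entries of $\hat S_l$, $l<k$, are at most $\Xi_kH+1\le2\Xi_kH$ in absolute value. An update takes three operations, and the multiplier is at most one in absolute value. So each entry of $\hat S_{l+1}$ differs from the result of an exact step on $\hat S_l$ by at most $10\uu\,\Xi_kH$.

These errors lie in rows $J_{l+1}$ and columns $[l+1,n]$. They can be moved to the same positions of the input without affecting the first $l$ steps. Hence $\hat S_k$ is the exact Schur complement, with respect to the block $I_{k-1}\times[k-1]$, of a matrix $\hat A=A+E$ with
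$$\|E\|\le10n^2\uu\,\Xi_kH.$$
For $k=1$ this gives the norm bound, so let $k\ge2$. Put $B:=A_{I_{k-1},[k-1]}$ and $\hat B:=\hat A_{I_{k-1},[k-1]}$. The form of $W_k$ gives $\|A_{[n],[k-1]}x\|\le\|W_k\|\,\|Bx\|$ for all $x$. Therefore $\|B^{-1}\|\le\Xi_k/\sigma_k$ and $\|E\|\,\|B^{-1}\|\le\Delta_k/4\le1/4$. It follows that $\|\hat B^{-1}\|\le2\|B^{-1}\|$, and
$$
\hat V:=\begin{bmatrix}-\hat B^{-1}\hat A_{I_{k-1},[k,n]}\\ \Id\end{bmatrix}\quad\mbox{satisfies}\quad\|\hat V\|\le4\,\Xi_kH/\sigma_k.
$$
The matrix $\hat A\hat V$ vanishes on the rows $I_{k-1}$ and equals $\hat S_k$ on $J_k$, so $W_k\hat A\hat V=\hat S_k$. Also $W_kA=[\,0\;\;S_k\,]$, so $W_kA\hat V=S_k$. Thus
$$\|\hat S_k-S_k\|=\|W_kE\hat V\|\le\Delta_k.$$
The assertion about the pivot now follows from the gaps in the definition of $\Event_{\rm fl}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
On $\Event_{\rm fl}$ we have $2\Delta_n<|U_{n,n}|\le M(A)$. So Lemma~\ref{lem:fl} gives all the claims about the computation, and the conditional tail bound follows from Theorem~\ref{thm:A}(i). It remains to bound $\Prob(\Event_{\rm fl}^c)$.

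We first check that $\Exp\Delta_n\le\uu\,n^C$. If $w$ is the longest row of $W_l$, then given the first $l-1$ columns, an entry of $S_l$ has law $N(0,\|w\|^2)$. By Corollary~\ref{cor:M}, $\Exp\|w\|^{18}\le\Exp M(A)^{18}\le Cn^9$, and so $\Exp\,\Xi_n^{18}\le n^C$. Next, $s_{\min}(A_{[n],[n-1]})^{-2}$ is at most the sum of the inverse squared distances from each column of $A_{[n],[n-1]}$ to the span of the others. Each distance has law $\chi_2$, so $\Exp\,\sigma_n^{-3/2}\le Cn$. H\"older's inequality with exponents $6,6,3/2$ gives the claim.

If a gap condition fails at step $k$, then $|\ip{w}{A_{[n],k}}|\le2\Delta_k$, where $w$ is a row of $W_k$, or the sum or difference of two distinct rows. There are at most $n^2$ such vectors up to sign, and each has norm at least one. Condition on the first $k-1$ columns, writing $\tilde\Prob$ and $\tilde\Exp$, and fix $w$. Then $\xi:=\ip{w}{A_{[n],k}}/\|w\|$ is standard Gaussian, $H^2-\xi^2$ is independent of $\xi$, and $\lambda:=2\Delta_k/H^2$ is a constant. Hence
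$$
\tilde\Prob\{|\xi|\le\lambda H^2\}\le\tilde\Prob\{|\xi|\le2\lambda(H^2-\xi^2)\}+\tilde\Prob\{|\xi|\ge1/(2\lambda)\}\le2\lambda\,\tilde\Exp H^2+2\lambda\le8\,\tilde\Exp\Delta_k.
$$
Summing over $w$ and $k$, and using $\Prob\{\Delta_n>1\}\le\Exp\Delta_n$, we get $\Prob(\Event_{\rm fl}^c)\le(1+8n^3)\,\Exp\Delta_n\le\uu\,n^{C}$.
\end{proof}

\section{Further questions}

{\bf A limit law.}
We do not prove that $\gf(A)\sqrt{\log n/n}$ converges in distribution. By \eqref{eq:pivots} and Proposition~\ref{prop:typ}, entries larger than $C\sqrt n$ occur before the last $m$ steps with probability $O(m^{-2})$. A limit law would therefore have to describe the last few steps, where the conditioning on the polytope is not negligible.

\medskip

{\bf The constant in the tail.}
The constants in parts (i) and (ii) of Theorem~\ref{thm:A} do not match. It is natural to ask whether the logarithm of the tail probability, divided by $\log^2t$, converges when $t\to\infty$ and $\log t=o(n)$.

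\medskip

{\bf Other distributions, and smoothed analysis.}
Our proof uses rotational invariance and the central symmetry of the measures $\mu_k$. It does not apply to general i.i.d.\ entries or to a Gaussian perturbation of a fixed matrix. For perturbations of inverse polynomial size, Urschel \cite{Urschel} bounds the growth factor by $n^{O(\log\log n)}$, and we do not know whether a polynomial bound holds.

\appendix

\section{Proofs of the auxiliary estimates}

\begin{proof}[Proof of Lemma~\ref{lem:Delta}]
Write $b_j:=b_j(y)$, and note that $m_j=m+k-j>m$. If $b_j\le\eta\sqrt{2\log m_j}$, then on $\Event_k$,
\begin{equation}\label{eq:small}
z_j-b_j\ge(1-2\eta)\sqrt{2\log m_j}\ge1,\qquad e^{-(z_j-b_j)^2/2}\le m_j^{-1+4\eta}.
\end{equation}

{\bf Case (1).} Here \eqref{eq:small} holds for every $j<k$. For $x\in\{m,2m,4m,\dots\}$ let $\mathcal B_x:=\{j<k:\ x\le m_j<2x\}$, a set of at most $x$ indices. If $i,j\in\mathcal B_x$ and $|i-j|\ge(2x)^\varepsilon$, then $|\ip{v_i}{v_j}|\le x^{-\kappa}$. So the Gram matrix of $(v_j)_{j\in\mathcal B_x}$ has absolute row sums, and hence norm, at most $1+2(2x)^\varepsilon+x^{1-\kappa}\le2x^{1-\kappa}$. By the Cauchy--Schwarz inequality,
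$$\sum_{j\in\mathcal B_x}b_j\le\sqrt2\,x^{1-\kappa/2}\|y\|.$$
Since $4\eta=\kappa/5$, we conclude that
$$\Delta(y)\le\sqrt2\,\|y\|\sum_xx^{4\eta-\kappa/2}\le C\sqrt{\log m}\;m^{-3\kappa/10}\le m^{-\kappa/4}.$$

{\bf Case (2).} If $k-j\ge m_j^\varepsilon$, then $b_j\le s_*m_j^{-\kappa}\le\eta\sqrt{2\log m_j}$, so \eqref{eq:small} applies. These indices contribute at most
$$s_*\sum_{q>m}q^{-1-\kappa+4\eta}\le Cs_*m^{-4\kappa/5}.$$
If $k-j<m_j^\varepsilon$, then $m_j\le2m$, so there are at most $(2m)^\varepsilon$ such indices. For each of them $b_j\le(1-\varepsilon_0)s_*$, whence
$$z_j-b_j\ge(\varepsilon_0-2\eta)\sqrt{2\log m}\ge\tfrac12\varepsilon_0\sqrt{2\log m}\ge1$$
and $e^{-(z_j-b_j)^2/2}\le m^{-2\varepsilon}$. They contribute at most $2s_*m^{-\varepsilon}$. Since $\varepsilon\ge\kappa$, the total is at most $m^{-\kappa/4}$.
\end{proof}

\begin{lemma}\label{lem:sums}
If $m_h\ge m_*$, the numbers $\omega_k$ in \eqref{eq:omega} satisfy $\omega_k\ge a$ and \eqref{eq:sums}.
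\end{lemma}
\begin{proof}
The terms with $d=h-k\le1000a$ contribute at most $6000$ to \eqref{eq:sums}. For $d>1000a$ write $\omega_k=d(1-\vartheta_d)$. We have $m_k=m_h+d\ge\max(m_*,d)$ and $\log m_k\le a+\log(1+d)$, so
$$
\vartheta_d\le\frac1d+2\max(m_*,d)^{-\delta/2}+2\sqrt{\frac{5(a+\log(1+d))}d}\le\frac12.
$$
Hence $\omega_k\ge d/2\ge a$ and $1/\omega_k\le(1+2\vartheta_d)/d$. The remaining terms of \eqref{eq:sums} therefore sum to at most
$$
\sum_{1000a<d<h}\frac1d+\sum_{d>1000a}\Big(\frac{2\vartheta_d}d+\frac8{d^{1+\delta}}+\frac{4a}{d^2}\Big).
$$
The first sum is at most $\log(n/a)$, and the second is bounded by a universal constant.
\end{proof}

\end{document}
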